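# Sharp global well-posedness in L² for the mass-critical quadratic Schrödinger system on the four-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the mass-resonant quadratic Schrödinger system on an arbitrary rectangular four-dimensional torus, where it is L²-critical. We prove that it is locally well-posed in L² with an analytic flow, and globally well-posed for all data with mass below that of the Euclidean ground state. Every finite-time singularity concentrates at least the ground-state mass at a point, and blow-up occurs at exactly that mass. These results hold although the critical Strichartz estimate fails on the square torus.

## 1. Introduction

Let $\mathbb T=\mathbb R^4/\Lambda$, where $\Lambda=\prod_j2\pi\ell_j\mathbb Z$ and the $\ell_j>0$ are arbitrary. For $w=(u,v)$ consider

$$
(i\partial_t+\Delta)u=-v\bar u,\qquad (i\partial_t+\tfrac12\Delta)v=-u^2. \tag{1}
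$$

The mass is $M(w)=\|u\|_2^2+\|v\|_2^2$. On $\mathbb R^4$ it is invariant under the scaling $\lambda^2w(\lambda^2t,\lambda x)$. Let $\Phi\in H^1(\mathbb R^4;\mathbb R^2)$ be a ground state [HOT] of

$$
-\Delta\Phi_1+\Phi_1=\Phi_1\Phi_2,\qquad -\tfrac12\Delta\Phi_2+2\Phi_2=\Phi_1^2,
$$

and put $M_*=M(\Phi)$.

### Previous results

The system is energy-critical in dimension six and mass-critical in dimension four. Song, Xue and Zhang [SXZ] transferred the Euclidean energy-critical theory to $\mathbb T^6$. They followed the method of Ionescu and Pausader [IP]; for scalar energy-critical equations on tori see also [Y, Kw]. On $\mathbb R^4$, Inui, Kishimoto and Nishimura [IKN] proved scattering in $L^2$ below $M_*$.

The mass-critical problem on a torus meets an obstruction that the energy-critical problem does not. The $L^{2(d+2)/d}_{t,x}$ Strichartz estimate, on which the Euclidean theory rests, fails for $L^2$ data on the square torus [B1]. The known results stop short of the critical space:

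- Critical local well-posedness on tori is known at positive critical regularity [KK]. The same is true for quadratic derivative systems [HKO].
- For the cubic equation on $\mathbb T^2$, Herr and Kwak [HK] proved large-data global well-posedness in $H^s$ for every $s>0$, below the ground state in the focusing case. They also proved that the flow is not uniformly continuous on small balls of $L^2$.
- For the quintic equation on the circle, global well-posedness is known for $s>0$ with small mass [SY], and for $s>1/3$ [D]. Uniform continuity again fails in $L^2$; see [DFGGL].
- The $L^2$ well-posedness theorems of [LO] and [DFGGL] concern mass-subcritical equations.

For (1) on $\mathbb T$, the estimates of [BD] give local well-posedness for $s>0$. I know of no result at $s=0$, even for small data.

### The result

Solutions are taken in the space $X(I)\subset C(I;L^2)$ defined in Section 2.

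**Theorem.** *Let $\mathbb T$ be any rectangular four-torus.*

1. *Every $w_0\in L^2(\mathbb T;\mathbb C^2)$ has a unique maximal solution of (1). It conserves mass. On compact subintervals of its lifespan it depends real-analytically on $w_0$.*

2. *If $M(w_0)<M_*$, the solution is global. For $m<M_*$ there is $C=C(m)$ such that solutions of mass at most $m$ satisfy $\|w\|_{X(I)}\le C$ for $|I|\le1$, and*
$$\|w(t)-w'(t)\|_2\le Ce^{C|t|}\|w_0-w_0'\|_2 .$$
*Moreover, $\|w(t)\|_{H^s}\lesssim_{s,m} e^{C|t|}\|w_0\|_{H^s}$ for $0\le s\le1$.*

3. *Suppose a solution of any mass has a finite maximal time $T^*$. Then there are $t_n\to T^*$ and $x_*\in\mathbb T$ such that, for every $r>0$,*
$$\liminf_{n}\int_{B(x_*,r)}|w(t_n,x)|^2dx\ge M_* .$$

4. *There is a solution of mass exactly $M_*$ that blows up in finite time.*

To my knowledge this is the first global well-posedness theorem in the critical space for a mass-critical Schrödinger model with power-type nonlinearity on a compact manifold. The proof uses the resonance structure of (1) and does not apply to the scalar equations above.

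The regularity is optimal, as well as the threshold. For a frequency $\xi$ of $\mathbb T$, the pair $(\sqrt2\,\omega e^{i\theta},\omega e^{2i\theta})$ with $\theta=\xi\cdot x-t|\xi|^2+\omega t$ solves (1). Let $s<0$, and compare $\omega=\delta|\xi|^{-s}$ with $\omega+\pi/t_0$ as $|\xi|\to\infty$. This shows that the time-$t_0$ map is not uniformly continuous on any ball about $0$ in $H^s$.

### Method

The resonance function of (1) is

$$
|\xi|^2+|\xi'|^2-\tfrac12|\xi+\xi'|^2=\tfrac12|\xi-\xi'|^2. \tag{2}
$$

In [SXZ] this identity treats interactions of very different frequencies. Comparable frequencies are treated there by the $L^3$ Strichartz estimate, which is the one that fails in dimension four. We use (2) at every scale and location through a Whitney decomposition, as in [TVV]. We then sum without loss, using a discrete form of an inequality from [MVV, BV].

The resulting trilinear estimate gains a weak norm of all three factors. This allows us to treat large data by removing one bubble at a time, in the spirit of [B2]. The extinction argument is adapted from [IP], and the blow-up construction from [BGT].

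## 2. Notation and cited results

Constants may depend on $\mathbb T$. Let $\Gamma=\prod_j\ell_j^{-1}\mathbb Z$ be the frequency lattice, and let $\Omega=\prod_j[-\pi\ell_j,\pi\ell_j)$. Functions are $\mathbb C^2$-valued.

Put $S(t)=\operatorname{diag}(e^{it\Delta},e^{it\Delta/2})$ on $\mathbb T$, and let $S_0(t)$ be the same group on $\mathbb R^4$. Set

$$
F(w,w')=\big(\tfrac12(v\bar u'+v'\bar u),\,uu'\big),\qquad F(w)=F(w,w),
$$

$$
D(w,w')(t)=i\int_{t_0}^tS(t-t')F(w,w')(t')\,dt'.
$$

For $w,w'\in C(I;L^2)$, this integral is defined in $H^{-3}$.

For a Hilbert-valued function $h$, let $\operatorname{var}h=\sup\big(\sum_j\|h(t_j)-h(t_{j-1})\|^2\big)^{1/2}$, the supremum being over finite increasing sequences of times. This quantity is subadditive under concatenation of intervals. For a compact interval $I$, let $X(I)$ be the Banach space of $w\in C(I;L^2)$ with

$$
\|w\|_{X(I)}=\sup_{t\in I}\|w(t)\|_2+\operatorname{var}\big(S(-t)w(t)\big)<\infty .
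$$

We also use this norm for right-continuous functions. A *solution* lies in $X(I)$ on compact subintervals and satisfies $w=S(t-t_0)w(t_0)+D(w,w)$.

A *cube* $Q$ always means $K(k+[0,1)^4)$ with $k\in\mathbb Z^4$ and side $K\in\{1,2,4,\dots\}$. Its sharp Fourier projection is $P_Q$. Fix an even $\chi\in C_c^\infty(\mathbb R^4;[0,1])$ equal to $1$ on the unit ball, and let $\chi_L$ be the Fourier multiplier with symbol $\chi(\xi/L)$.

Besides the Euclidean $L^3_{t,x}$ Strichartz estimates, we use three results.

**(A)** ([KV, Theorem 1.1], based on [BD], combined with Galilean invariance.) For $p>3$ and $|I|\le1$,
$$\|P_QS(t)f\|_{L^p(I\times\mathbb T)}\lesssim_pK^{2-6/p}\|f\|_2 .$$

**(B)** (The embedding $V^2_{rc}\subset U^r$ [HHK].) Let $r>2$, and let $h$ be right-continuous with $\sup\|h\|+\operatorname{var}h\le1$. Then, except at the right endpoint, $h=\sum\lambda_kh_k$ with $\sum|\lambda_k|\lesssim_r1$. Here each $h_k$ is an *atom*: a step function $\sum_j1_{[t_{j-1},t_j)}\phi_j$ with $\sum_j\|\phi_j\|^r\le1$.

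**(C)** ([IKN], after the substitution $w\mapsto-w$.) If $\phi\in L^2(\mathbb R^4)$ and $M(\phi)<M_*$, then (1) on $\mathbb R^4$ has a global solution $U\in C(\mathbb R;L^2)\cap L^3(\mathbb R^{1+4})$ with $U(0)=\phi$.

## 3. A trilinear estimate without loss

In this section $|I|\le1$. Define

$$
\alpha_Q(a)=K^{-1/5}\|P_Qa\|_{L^{10/3}(I\times\mathbb T)},\qquad \|a\|_{Z(I)}=\sup_Q\alpha_Q(a),\qquad \|f\|_B=\sup_QK^{-2}\|P_Qf\|_\infty .
$$

Bernstein's inequality gives $\|f\|_B\lesssim\|f\|_2$.

**Lemma 1.** *If $a$ is right-continuous and $\|a\|_{X(I)}\le1$, then*

$$
\alpha_Q(a)\lesssim\big(K^{-2}\|P_Qa\|_{L^\infty(I\times\mathbb T)}\big)^{1/20}, \tag{3}
$$

$$
\sum_Q\alpha_Q(a)^{11/5}\lesssim1. \tag{4}
$$

*The sum runs over cubes of all sizes.*

*Proof.* By (A) and (B), $\|P_Qa\|_{L^{19/6}}\lesssim K^{2/19}$. Hölder's inequality between $L^{19/6}$ and $L^\infty$ gives (3).

For (4), put $r=11/5$ and $q=40/21$. First let $a=S(t)f$ and $g=\hat f$, normalized by $\|g\|_{\ell^2}=1$. Interpolate (A) at $p=19/6$ with the trivial $\ell^1\to L^\infty$ bound. This gives

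$$\alpha_Q(a)\lesssim K^{2-4/q}\|g\|_{\ell^q(Q)}.$$

Split $g=g_K+g^K$, where $g_K=g1_{|g|\le K^{-2}}$. By Hölder's inequality on $Q\cap\Gamma$, and since $r>2$,

$$
\sum_Q\big(K^{2-4/q}\|g_K\|_{\ell^q(Q)}\big)^r\lesssim\sum_\xi|g(\xi)|^r\sum_{K^2\le1/|g(\xi)|}K^{2r-4}\lesssim1 .
$$

Since $q<2$,

$$
\sum_Q\big(K^{2-4/q}\|g^K\|_{\ell^q(Q)}\big)^q=\sum_\xi|g(\xi)|^q\sum_{K^2>1/|g(\xi)|}K^{2q-4}\lesssim1 .
$$

As $\ell^q\subset\ell^r$, this proves (4) for free solutions.

For an atom $a=\sum_j1_{[t_{j-1},t_j)}S(t)\phi_j$, the inequality $r\le10/3$ gives $\alpha_Q(a)^r\le\sum_j\alpha_Q(S(t)\phi_j)^r$. So (4) holds for atoms, and (B) gives the general case. ∎

Call two cubes of equal side *adjacent* if their closures meet. Call $(Q,Q')$ a *Whitney pair* if the cubes have the same side $K$, their parents are adjacent, and either $K=1$ or $Q,Q'$ are not adjacent. The products $Q\times Q'$ of Whitney pairs partition $\mathbb R^4\times\mathbb R^4$.

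Let $\mathcal W$ be the set of triples $(Q,Q',Q'')$ in which $(Q,Q')$ is a Whitney pair and $Q''$ is one of the 16 cubes of side $K$ that make up $Q+Q'$. For such a triple,

$$
|\xi-\xi'|+|2\xi-\xi''|\lesssim K\qquad(\xi\in Q,\ \xi'\in Q',\ \xi''\in Q''). \tag{5}
$$

In particular, each cube occurs in $O(1)$ triples.

**Proposition 2.** *Let $a,b,c$ be right-continuous, with bounded Fourier supports and $X(I)$-norms at most $1$. Then*

$$
\Big|\int_I\int_{\mathbb T}a_1b_1\bar c_2\Big|\lesssim\sup_{\mathcal W}\big(\alpha_Q(a)\alpha_{Q'}(b)\alpha_{Q''}(c)\big)^{1/10}.
$$

*Proof.* The integral is the sum over $\mathcal W$ of the same expression for $P_Qa$, $P_{Q'}b$, $P_{Q''}c$. Fix a triple, rename these pieces $a,b,c$, and extend them by zero outside $I$. Write $\alpha,\beta,\gamma$ for their three coefficients. We claim

$$
\Big|\iint a_1b_1\bar c_2\Big|\lesssim\alpha^{1/2}\beta\gamma+\alpha\beta^{1/2}\gamma+\alpha\beta\gamma^{1/2}. \tag{6}
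$$

Take $m\in\mathcal S(\mathbb R)$ with $\int m=1$ and $\operatorname{supp}\hat m\subset[-\frac18,\frac18]$. Define

$$
a^{\rm lo}(t)=\int K^2m(K^2s)\,S(s)a(t-s)\,ds,\qquad a^{\rm hi}=a-a^{\rm lo}.
$$

On functions with spectrum in a cube of side $K$, the operator $S(s)$ has $L^{10/3}$ norm $O((1+K^2|s|)^3)$. To see this, localize its symbol smoothly near the cube. After translation, modulation and rescaling, the Euclidean kernel is the inverse Fourier transform of a fixed bump times $e^{-i\mu K^2s|\zeta|^2}$, with $\mu\in\{1,\frac12\}$. The $H^3$ norm of this symbol bounds the $L^1$ norm of the kernel, and periodization does not increase the latter. Hence

$$\|a^{\rm lo}\|_{L^{10/3}(\mathbb R\times\mathbb T)}+\|a^{\rm hi}\|_{L^{10/3}(\mathbb R\times\mathbb T)}\lesssim K^{1/5}\alpha .$$

Let $h(t)=S(-t)a(t)$. Then

$$
\int_{\mathbb R}\|h(t)-h(t-s)\|_2^2dt=\int_0^{|s|}\sum_{k\in\mathbb Z}\|h(t+ks)-h(t+(k-1)s)\|_2^2dt\lesssim|s| .
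$$

Minkowski's inequality gives $\|a^{\rm hi}\|_{L^2_{t,x}}\lesssim K^{-1}$. Interpolating the two bounds,

$$\|a^{\rm hi}\|_{L^{5/2}_{t,x}}\lesssim K^{-2/5}\alpha^{1/2}.$$

The same estimates hold for $b$ and $c$.

If $K>1$, then $|\xi-\xi'|\ge K$ on $Q\times Q'$, so (2) is at least $K^2/2$. The three low modulations add up to at most $3K^2/8$. Therefore $\iint a_1^{\rm lo}b_1^{\rm lo}\bar c_2^{\rm lo}=0$, and

$$
\iint a_1b_1\bar c_2=\iint\big(a_1^{\rm hi}b_1\bar c_2+a_1^{\rm lo}b_1^{\rm hi}\bar c_2+a_1^{\rm lo}b_1^{\rm lo}\bar c_2^{\rm hi}\big).
$$

Hölder's inequality with $\frac25+\frac3{10}+\frac3{10}=1$ gives (6), since the powers of $K$ cancel. If $K=1$, then $\|a\|_{L^2_{t,x}}\le1$, so $\|a\|_{L^{5/2}}\le\alpha^{1/2}$ and (6) follows directly.

Finally,

$$\alpha^{1/2}\beta\gamma\le(\alpha\beta\gamma)^{1/10}\big(\alpha^{11/5}+\beta^{11/5}+\gamma^{11/5}\big),$$

and likewise for the other two terms. Sum over $\mathcal W$ using (4). ∎

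Put $[w]_I=\|w\|_{X(I)}^{9/10}\|w\|_{Z(I)}^{1/10}$, so that $[w]_I\lesssim\|w\|_{X(I)}$. By (3), on bounded subsets of $X(I)$,

$$
[w]_I\lesssim\sup_{t\in I}\|w(t)\|_B^{1/200}. \tag{7}
$$

**Corollary 3.** *Let $w,w'\in X(I)$, and let $c$ be right-continuous with bounded Fourier support. Then $D(w,w')\in X(I)$, and*

$$
\Big|\int_I\langle F(w,w'),c\rangle dt\Big|\lesssim[w]_I[w']_I\|c\|_X,\qquad\|D(w,w')\|_X\lesssim[w]_I[w']_I. \tag{8}
$$

*Suppose one of $w,w',c$ has spectrum in $\{|\xi|\le C_0N\}$ and another in $\{|\xi|\ge LN\}$, where $N,L\ge1$. Then*

$$
\Big|\int_I\langle F(w,w'),c\rangle dt\Big|\lesssim_{C_0}L^{-1/100}\|w\|_X\|w'\|_X\|c\|_X. \tag{9}
$$

*If these two functions are $w$ and $w'$, the same gain holds for $\|D(w,w')\|_X$.*

*Proof.* The pairing is a sum of three forms of the type in Proposition 2, or their conjugates. Apply the proposition to $\chi_Rw$, $\chi_Rw'$, $c$ and let $R\to\infty$. This gives the first bound in (8).

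For (9), we may assume $L$ is large. By (5), only triples with $K\gtrsim LN$ contribute. For these, (3) and Bernstein's inequality bound the coefficient of the normalized low-frequency function by $C(N/K)^{1/10}\lesssim L^{-1/10}$.

To estimate $D$, dualize the supremum and the variation of $S(-t)D$. The test functions are $c=\sum1_{[t_{j-1},t_j)}S(t)\phi_j$, with trigonometric polynomials $\phi_j$ and $\sum\|\phi_j\|_2^2\le1$. They satisfy $\|c\|_X\le3$.

Finally, $[w-\chi_Rw]_I\to0$ by (7), because $w(I)$ is compact in $L^2$. So $D(w,w')$ is the limit in the $X$-norm of the continuous functions $D(\chi_Rw,\chi_Rw')$. ∎

These bounds also hold when the time integration is restricted to a subinterval $J$, with the norms on the right taken on $J$.

## 4. Local theory

By (4), the map $J\mapsto\sum_Q\alpha_Q(w|_J)^{10/3}$ is an absolutely continuous measure on $I$ of total mass $O(\|w\|_X^{10/3})$. This has two consequences:

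- $[w]_J\to0$ as $|J|\to0$.
- If $\|w\|_{X(I)}\le A$ and $\delta>0$, then $I$ splits into at most $C(A,\delta)$ intervals with $[w]_J\le\delta$.

**Lemma 4 (stability).** *Let $|I|\le1$ and $\|W\|_{X(I)}\le A$. Suppose*
$$W=S(t-t_0)f+D(W,W)+e,\qquad\|e\|_{X(I)}\le\varepsilon\le\varepsilon_0(A).$$
*Then there is a solution $w$ on $I$ with $w(t_0)=f$ and $\|w-W\|_{X(I)}\le C(A)\varepsilon$.*

*Proof.* Split $I$ as above, with $\delta$ a small constant and $t_0$ an endpoint. On a piece $J$ whose endpoint nearer to $t_0$ is $t_j$, the difference $z=w-W$ must solve

$$z=S(t-t_j)\big(z(t_j)+e(t_j)\big)-e+D(2W+z,z),$$

with $D$ based at $t_j$. By (8), this is a contraction on the ball of radius $C(\|z(t_j)\|_2+\varepsilon)$ in $X(J)$, provided that radius is small. Start from $z(t_0)=-e(t_0)$ and iterate over the pieces. ∎

**Proof of part 1.** For existence, apply Lemma 4 to $W=S(t)w_0$ on a short interval. The error $-D(W,W)$ is then small by (8).

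Two solutions with the same data satisfy $\|w-w'\|_{X(J)}\lesssim[w+w']_J\|w-w'\|_{X(J)}$. Taking $J$ short gives uniqueness.

Lemma 4 with $W=w$ constructs the solutions for nearby data on any compact part of the lifespan. The contractions are polynomial maps, so the dependence on the data is real-analytic.

Since $\operatorname{Im}\langle F(f),f\rangle=0$ for smooth $f$,

$$
\|\chi_Rw(t)\|_2^2-\|\chi_Rw(t_0)\|_2^2=-2\operatorname{Im}\int_{t_0}^t\langle F(w)-F(\chi_R^2w),\chi_R^2w\rangle\,dt' .
$$

The right side tends to zero as $R\to\infty$, by (7) and (8). So mass is conserved. ∎

We record two further facts about solutions.

*Continuity.* The norm $\|w\|_{X(J)}$ is continuous in the endpoints of $J$. Indeed, the variation is subadditive, and on a short interval $J'$ it is $O([w]_{J'}^2)=o(1)$.

*Continuation.* Suppose $\|w\|_{X([T_1,T])}$ stays bounded as $T\uparrow T^*<\infty$. Then $S(-t)w(t)$ has finite variation, so it converges as $t\uparrow T^*$. The solution therefore extends past $T^*$. The same holds backward in time.

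## 5. One Euclidean bubble

In this section $N=N_n\to\infty$, and $I_n\ni0$ are compact intervals with $|I_n|\to0$. Duhamel integrals are based at $0$, and $X=X(I_n)$. The *core* is

$$I_n^R=\{t\in I_n:|t|\le RN^{-2}\}.$$

For functions on $\mathbb R^4$ define

$$
T_N\psi(x)=N^2\psi(Nx)\quad(x\in\Omega),\qquad\Pi_N\psi(x)=\sum_{\gamma\in\Lambda}N^2\psi(N(x+\gamma)).
$$

The map $T_N:L^2(\mathbb R^4)\to L^2(\mathbb T)$ is a contraction. Its adjoint $T_N^*f(y)=N^{-2}f(y/N)1_{N\Omega}(y)$ is an isometry. Uniformly for $\psi$ in bounded subsets of the Schwartz class,

$$
\|\Pi_N\psi-T_N\psi\|_\infty\lesssim N^{-10},\qquad S(t)\Pi_N\psi=\Pi_NS_0(N^2t)\psi. \tag{10}
$$

The Fourier coefficients of $\Pi_N\psi$ are a constant times $N^{-2}\hat\psi(\xi/N)$.

If $f_n$ is bounded in $L^2(\mathbb T)$ and $T_N^*f_n\rightharpoonup f$, then for fixed $L$,

$$
T_N^*\chi_{LN}f_n\to\chi_Lf\quad\text{pointwise and boundedly.} \tag{11}
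$$

Indeed, $N^{-2}\chi_{LN}f_n(y/N)$ is the pairing of $f_n$ with $\Pi_N[k(\cdot-y)]$, where $k$ is the Euclidean kernel of $\chi_L$.

Given $(\phi,G)\in L^2(\mathbb R^4)\times L^{3/2}(\mathbb R^{1+4})$, put

$$
h(s)=\phi+i\int_0^sS_0(-\sigma)G(\sigma)d\sigma,\qquad U(s)=S_0(s)h(s).
$$

We transplant $U$ to the torus by

$$U_n(t)=E_n(\phi,G)(t):=S(t)T_Nh(N^2t).$$

The dual Strichartz estimate gives $\|h(b)-h(a)\|_2\lesssim\|G\|_{L^{3/2}([a,b]\times\mathbb R^4)}$. So $h$ is continuous, has limits at $\pm\infty$, and has finite variation. Moreover,

$$
\|U_n\|_X+\|U\|_{L^3}\lesssim\|\phi\|_2+\|G\|_{L^{3/2}}. \tag{12}
$$

Suppose $\phi$ is Schwartz, and $G$ has compact time support and is bounded with values in the Schwartz class. Applying (10) to $h$ and $h'$ gives

$$
\|U_n-\Pi_NU(N^2\cdot)\|_X\to0. \tag{13}
$$

Call $(\phi,G)$ *regular* if the spatial Fourier transforms lie in $C_c^\infty(\mathbb R^4)$ and $C_c^\infty(\mathbb R^{1+4})$, respectively. Regular pairs are dense.

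**Lemma 5.** *For every $(\phi,G)$:*

*(a)* $\displaystyle\lim_{R\to\infty}\limsup_n\sup_{t\in I_n\setminus I_n^R}\|U_n(t)\|_B=0$.

*(b)* $\|D(U_n,U_n)-E_n(0,F(U))\|_X\to0$.

*Proof.* (a) Since $h$ has limits at $\pm\infty$ and $\|\cdot\|_B\lesssim\|\cdot\|_2$, it suffices to treat $g=S(t)\Pi_N\psi$ with $\psi$ Schwartz. For $|s|\ge1$, the explicit Euclidean kernel gives

$$|S_0(s)\psi(y)|\lesssim s^{-2}(1+|y/s|)^{-5}.$$

Sum this over the lattice $N\Lambda$, with $s=N^2t$ and $|s|\ge R$. We get

$$N^{-2}\|g\|_\infty\lesssim s^{-2}\big(1+(s/N)^4\big)\le R^{-2}+|I_n|^2=:\delta .$$

The kernel of $P_Q$ has $L^{4/3}$ norm $O(K)$, so $\|P_Qg\|_\infty\lesssim K\|g\|_4\lesssim KN\delta^{1/2}$. Summing Fourier coefficients also gives $\|P_Qg\|_\infty\lesssim K^4N^{-2}$. Thus

$$K^{-2}\|P_Qg\|_\infty\lesssim\min\{(N/K)\delta^{1/2},(K/N)^2\}\le\delta^{1/3}.$$

(b) By (8) and (12), both terms are Lipschitz on bounded sets of pairs $(\phi,G)$, uniformly in $n$. So we may take the pair regular, and replace $U_n$ by $V_n=\Pi_NU(N^2\cdot)$.

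First consider times outside the core. As $n\to\infty$ and then $R\to\infty$, their contribution to $D$ vanishes by (a), (7) and (8). Also $E_n(0,1_{|s|>R}F(U))$ is small by (12).

By (13), the remaining difference is, up to $o(1)$, the Duhamel integral of

$$1_{I_n^R}(t)\big[F(V_n(t))-N^2\Pi_NF(U(N^2t))\big].$$

Since $F(T_N\psi)=N^2T_NF(\psi)$, (10) shows that this function is uniformly $O(N^{-8})$. The $X$-norm of a Duhamel integral is at most twice the $L^1_tL^2_x$ norm of its integrand, so (b) follows. ∎

**Lemma 6.** *Let $Y_n$ be solutions on $I_n$, bounded in $X$, with $T_N^*Y_n(0)\rightharpoonup0$. Then:*

*(a) $\sup_{t\in I_n^R}|\langle Y_n(t),T_N\psi\rangle|\to0$ for every $R$ and every $\psi\in L^2(\mathbb R^4)$.*

*(b) $\|D(U_n,Y_n)\|_X\to0$ for every $(\phi,G)$.*

*Proof.* (a) It suffices to prove this along a subsequence of any given subsequence. So assume that the endpoints of $N^2I_n$ converge in $[-\infty,\infty]$, and let $J$ be the limiting interval. Put

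$$g_n(s)=T_N^*S(-s/N^2)Y_n(s/N^2)\qquad(s\in N^2I_n),$$

and extend $g_n$ continuously by constants to $\mathbb R$. If $\hat\psi\in C_c^\infty$, then, uniformly in $s$,

$$
\langle g_n(s),\psi\rangle=i\int_0^{s/N^2}1_{I_n}(t)\langle F(Y_n(t)),S(t)\Pi_N\psi\rangle\,dt+o(1). \tag{14}
$$

On each core the integrand is $O(N^2)$, because $F(Y_n)$ is bounded in $L^1$. By Arzelà–Ascoli, along a subsequence, $g_n(s)\rightharpoonup g(s)$ locally uniformly in $s$.

The limit $g$ is weakly continuous and has finite variation, so it is strongly continuous. By (B) and the Strichartz estimate, $\rho(s)=S_0(s)g(s)$ lies in $L^3(\mathbb R^{1+4})$. By (10), $T_N^*Y_n(s/N^2)\rightharpoonup\rho(s)$ for $s$ in the interior of $J$.

By (9), replacing $Y_n$ by $\chi_{LN}Y_n$ in (14) costs $O(L^{-1/100})$, uniformly in $n$. After this replacement, rescaling, (11) and dominated convergence show that the integral tends to

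$$\int_0^s1_J(\sigma)\langle F(\chi_L\rho(\sigma)),S_0(\sigma)\psi\rangle\,d\sigma .$$

Letting $L\to\infty$, we obtain

$$g(s)=i\int_0^s1_J(\sigma)S_0(-\sigma)F(\rho(\sigma))\,d\sigma .$$

Let $y(s)$ be the $L^3$ norm of $\rho$ between times $0$ and $s$. The Strichartz estimate gives $y\lesssim y^2$. Since $y$ is continuous and $y(0)=0$, we get $g=0$.

Finally,

$$\langle Y_n(t),T_N\psi\rangle=\langle g_n(N^2t),S_0(-N^2t)\psi\rangle+o(1)$$

uniformly on the core, and $\{S_0(-s)\psi:|s|\le R\}$ is compact in $L^2$. This proves (a) for the chosen $\psi$, and then for all $\psi$ by density.

(b) Again take $(\phi,G)$ regular and replace $U_n$ by $V_n$, whose spectrum lies in $\{|\xi|\le C_0N\}$. Times outside the core are negligible as in Lemma 5. By Corollary 3, the part $(1-\chi_{LN})Y_n$ contributes $O(L^{-1/100})$.

For the remaining part, the $L^1_tL^2_x$ norm of $F(V_n,\chi_{LN}Y_n)$ on the core is at most

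$$
C\int_{N^2I_n^R}\big\||U(s)|\,|T_N^*\chi_{LN}Y_n(s/N^2)|\big\|_2\,ds+o(1).
$$

This tends to zero by (a), (11) and dominated convergence. Now let $L,R\to\infty$. ∎

**Corollary 7.** *Let $M(\phi)<M_*$, let $U$ be the solution given by (C), and put $U_n=E_n(\phi,F(U))$. Let $Y_n$ be as in Lemma 6. For large $n$, the solution $w_n$ with data $T_N\phi+Y_n(0)$ exists on $I_n$, and*
$$\|w_n-U_n-Y_n\|_X\to0 .$$

*Proof.* The function $W_n=U_n+Y_n$ is bounded in $X$. By Lemmas 5(b) and 6(b),
$$W_n=S(t)w_n(0)+D(W_n,W_n)+o(1)\quad\text{in }X.$$
Apply Lemma 4. ∎

## 6. Induction on the mass

For $x_0\in\Omega$ and $\xi\in\Gamma$ put

$$\mathcal G_{x_0,\xi}f(x)=\big(e^{-i\xi\cdot x}f_1(x+x_0),\ e^{-2i\xi\cdot x}f_2(x+x_0)\big).$$

The Galilean transformation $w(t)\mapsto S(t)\mathcal G_{x_0,\xi}S(-t)w(t)$ preserves solutions and $X$-norms. At time $t$ it equals $\mathcal G_{x_0+2t\xi,\xi}$ up to constant phases.

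Let $w_n$ be solutions on intervals $I_n$. A *bubble* of this sequence is a weak limit in $L^2(\mathbb R^4)$, along a subsequence, of

$$T_{N_n}^*\mathcal G_{x_n,\xi_n}w_n(t_n),\qquad t_n\in I_n,\quad N_n\to\infty .$$

Time translations and Galilean transformations do not change the set of masses of bubbles.

**Proposition 8.** *Let $w_n$ be solutions on compact intervals $I_n$ with $|I_n|\to0$. If $M(w_n)\le m<\infty$ and $\|w_n\|_{X(I_n)}\to\infty$, then there is a bubble of mass at least $M_*$.*

*Proof.* **Step 1: there is a bubble of mass at least $2\eta$, where $\eta=\eta(m)>0$.**

By continuity, choose $I_n'\subset I_n$ with $\|w_n\|_{X(I_n')}=\sqrt m+1$. Duhamel's formula and (8) give $1\lesssim[w_n]_{I_n'}^2$. So some cube $Q_n$, of side $N=N_n$, has $\alpha_{Q_n}(w_n|_{I_n'})\gtrsim_m1$.

By Bernstein's inequality this coefficient is at most $C\sqrt m\,(N^2|I_n|)^{3/10}$. Hence $N\to\infty$. By (3), along a subsequence, there are $t_n$, $x_n$ and a component $j\in\{1,2\}$ with

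$$N^{-2}|P_{Q_n}w_{n,j}(t_n,x_n)|\gtrsim_m1 .$$

Choose $\xi_n\in\Gamma$ so that $\tilde Q_n=Q_n-j\xi_n$ lies in $\{|\xi|\lesssim N\}$, and put $f_n=\mathcal G_{x_n,\xi_n}w_n(t_n)$. Then $|\langle T_N^*f_{n,j},k_n\rangle|\gtrsim_m1$, where

$$k_n(y)=N^{-4}1_{N\Omega}(y)\sum_{\xi\in\tilde Q_n\cap\Gamma}e^{i\xi\cdot y/N}.$$

Summing geometric series gives $|k_n(y)|\lesssim\prod_i(1+|y_i|)^{-1}$, which is in $L^2$. Along a subsequence these Riemann sums converge pointwise, hence in $L^2$. So a weak limit $\phi$ of $T_N^*f_n$ has $\|\phi\|_2\gtrsim_m1$.

**Step 2: removing the bubble.**

We prove the proposition by induction on $k$, for sequences with $M(w_n)\le\min(m,k\eta)$. The case $k=0$ is vacuous.

Take the bubble $\phi$ from Step 1. If $M(\phi)\ge M_*$, we are done. Otherwise, use the symmetries to arrange that $0\in I_n$ and $T_N^*w_n(0)\rightharpoonup\phi$. Let $U$ and $U_n$ be as in Corollary 7. Let $Y_n$ be the maximal solution with data $w_n(0)-T_N\phi$. Then $T_N^*Y_n(0)\rightharpoonup0$, and for large $n$,

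$$M(Y_n)=M(w_n)-M(\phi)+o(1)\le\min(m,(k-1)\eta).$$

Fix $A>\sqrt m$. We claim that for all large $n$ there is a compact interval $J_n^A$, with $0\in J_n^A\subset I_n$, on which $Y_n$ exists and has $X$-norm exactly $A$. Suppose not. By continuity and continuation, along a subsequence $Y_n$ exists on all of $I_n$ with norm at most $A$. Corollary 7 then bounds $\|w_n\|_{X(I_n)}$, a contradiction.

Apply Corollary 7 and Lemma 6(a) on $J_n^A$ for each large integer $A$. Diagonalize over $A$, over integers $R$, and over a countable dense set of $\psi$. This gives intervals $J_n=J_n^{A_n}$, with $A_n\to\infty$, such that

$$
\sup_{t\in J_n}\|w_n(t)-U_n(t)-Y_n(t)\|_2\to0, \tag{15}
$$

$$
\sup_{t\in J_n,\ |t|\le RN^{-2}}|\langle Y_n(t),T_N\psi\rangle|\to0\qquad\text{for all }R\text{ and all }\psi\in L^2. \tag{16}
$$

By the induction hypothesis, $(Y_n,J_n)$ has a bubble $\phi^*$ with $M(\phi^*)\ge M_*$. Denote its parameters by $t_n,x_n,\xi_n$ and $N'=N_n'$, and write $\mathcal G_n=\mathcal G_{x_n,\xi_n}$.

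**Step 3: $\phi^*$ is also a bubble of $w_n$.**

By (15) and (10), it suffices to show, along a subsequence, that

$$
\langle U_n(t_n),\mathcal G_n^{-1}\Pi_{N'}\psi\rangle\to0\qquad\text{whenever }\hat\psi\in C_c^\infty. \tag{17}
$$

Suppose first that $N^2|t_n|\to\infty$. Each component of the test function has $L^1$ norm $O(N'^{-2})$. Its spectrum is covered by $O(1)$ cubes of side comparable to $N'$. So the pairing is $O(\|U_n(t_n)\|_B)$, which tends to zero by Lemma 5(a).

Otherwise we may assume $N^2t_n\to s\in\mathbb R$. Then $U_n(t_n)-T_NU(s)\to0$ in $L^2$. Put

$$d_n=|\log(N'/N)|+N|x_n|+|\xi_n|/N .$$

Suppose $d_n$ is bounded along a subsequence. Then $\mathcal G_n^{-1}\Pi_{N'}\psi=\Pi_N\psi_n$, where $\psi_n$ is bounded in the Schwartz class and hence precompact in $L^2$. Now (16) forces $\phi^*=0$, which is false. Hence $d_n\to\infty$.

By density, replace $T_NU(s)$ by $\Pi_N\psi'$ with $\hat\psi'\in C_c^\infty$. After passing to a subsequence, one of three cases occurs.

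- If $|\log(N'/N)|\to\infty$, the $L^1$–$L^\infty$ bound shows that the pairing is $O(\min(N/N',N'/N)^2)$.
- If $N'\sim N$ and $|\xi_n|/N\to\infty$, the two spectra are eventually disjoint.
- If $N'\sim N$ and $N|x_n|\to\infty$, the pairing tends to zero by spatial decay.

This proves (17) and closes the induction. ∎

**Proof of part 2.** Fix $m<M_*$. There are $\tau,C>0$ such that every solution of mass at most $m$, on an interval of length at most $\tau$, has $X$-norm at most $C$. Otherwise Proposition 8 would give a bubble of mass at least $M_*$, whereas bubbles of such solutions have mass at most $m$.

The continuation criterion now gives global existence. Subadditivity gives the bound on unit intervals.

Apply Lemma 4 with $W=w'$ and $e=S(t)(w_0'-w_0)$. This gives the Lipschitz bound for $|t|\le1$ when $\|w_0-w_0'\|_2\le\varepsilon_0$. For larger differences, that bound follows from mass conservation. Iteration gives the factor $Ce^{C|t|}$.

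Finally, take $w'=w(\cdot,\cdot+y)$. The $H^s$ bound follows from the characterization of $H^s$, for $0<s\le1$, by $L^2$ norms of differences of translates. ∎

**Proof of part 3.** By the continuation criterion, there are compact intervals $I_n\subset[T^*-1/n,T^*)$ with $\|w\|_{X(I_n)}\ge n$. Proposition 8 gives a bubble $\phi$ with $M(\phi)\ge M_*$. Pass to a subsequence with $x_n\to x_*$. For all $r,R>0$, weak lower semicontinuity gives

$$
\liminf_n\int_{B(x_*,r)}|w(t_n)|^2\ge\liminf_n\int_{B(x_n,R/N_n)}|w(t_n)|^2\ge\int_{|y|\le R}|\phi|^2 .
$$

Let $R\to\infty$. ∎

## 7. Blow-up at the threshold

We prove part 4. Elliptic bootstrapping gives $\Phi\in H^k$ for every $k$. The equations then give $\Delta|\Phi|^2\ge|\Phi|^2$ outside a ball, so $\Phi$ decays exponentially by the maximum principle. By interpolation, so does each derivative.

Rescale the standing wave $(e^{it}\Phi_1,e^{2it}\Phi_2)$ and apply the pseudoconformal transformation. For $\lambda,t>0$ this gives the Euclidean solution

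$$
\Sigma(t,x)=\frac{\lambda^2}{t^2}\Big(e^{i\Theta}\Phi_1\big(\tfrac{\lambda x}t\big),\ e^{2i\Theta}\Phi_2\big(\tfrac{\lambda x}t\big)\Big),\qquad\Theta=\frac{|x|^2}{4t}-\frac{\lambda^2}t .
$$

Take a real $\zeta\in C_c^\infty(\operatorname{int}\Omega)$ equal to $1$ near $0$, and regard $W=\zeta\Sigma$ as a function on $\mathbb T$. The error

$$\mathcal E=\big(i\partial_t+\operatorname{diag}(\Delta,\tfrac12\Delta)\big)W+F(W)$$

vanishes on a fixed neighbourhood of $x=0$.

Let $\mathcal A$ be the Wiener algebra of $\mathbb T$, with norm $\|\hat f\|_{\ell^1}$. The group $S(t)$ acts isometrically on $\mathcal A$, and $H^3\subset\mathcal A$. For $0<t\le\lambda^2$,

$$
\|W(t)\|_{\mathcal A}\le C\|\hat\Sigma(t)\|_{L^1(\mathbb R^4)}\le C\lambda^2t^{-2},\qquad\|\mathcal E(t)\|_{\mathcal A}\le C_\lambda e^{-2c\lambda/t},
$$

where $C,c>0$ do not depend on $\lambda$. The first estimate holds because the functions $e^{ijt|y|^2/(4\lambda^2)}\Phi_j(y)$ stay bounded in the Schwartz class. The second follows from exponential decay.

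We solve

$$
z(t)=i\int_0^tS(t-t')\big[2F(W,z)+F(z)+\mathcal E\big](t')\,dt'
$$

in the unit ball of the norm $\sup_{0<t\le t_1}e^{c\lambda/t}\|z(t)\|_{\mathcal A}$. Since

$$\int_0^t\lambda^2t'^{-2}e^{-c\lambda/t'}dt'=\frac\lambda c\,e^{-c\lambda/t},$$

the term linear in $z$ has operator norm at most $1/4$ once $\lambda$ is fixed small. The other two terms, and the Lipschitz constant of the quadratic one, are $O_\lambda(t_1)$. For small $t_1$ the map is therefore a contraction.

Then $w=W+z$ solves (1) on $(0,t_1]$. It lies in $X$ on compact subintervals, since $F(w)$ is continuous with values in $L^2$. As $t\downarrow0$ we have $|w(t)|^2dx\rightharpoonup M_*\delta_0$. So $M(w)=M_*$, and $w(t)$ has no limit in $L^2$.

The function $\overline{w(t_1-t)}$ is thus a solution of mass $M_*$ that blows up at time $t_1$. This completes the proof of the Theorem. ∎
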